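# Homogenisation of incompressible flows driven by fractional Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-scale behaviour of solutions to
$$dX=V_0(X)\,dt+\sum_{k=1}^m V_k(X)\,dB^k,$$
where $B$ is a fractional Brownian motion and the $V_k$ are divergence-free vector fields, either periodic or stationary and ergodic. The Hurst parameter $H$ is arbitrary for additive noise and exceeds $\frac14$ otherwise. Assuming a finite Péclet number and a non-degeneracy condition, we show that the deviation of $X$ from the motion in the averaged fields rescales to a Wiener process. No mixing or smallness is required of the medium.

In particular, every periodic incompressible flow whose values are not confined to a hyperplane turns a subdiffusive particle into a diffusive one. A diffusive limit was previously known for shear flows. The proof has a parallel in the mechanism, found by Hairer and Li, by which a fast Markov variable erases the memory of a fractional noise. Our model has no such variable, but we extract one from the noise.

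## 1 Introduction

This article concerns a tracer suspended in a steady incompressible flow $b$ on $\mathbb R^d$, with position governed by
$$dX_t=b(X_t)\,dt+dB_t. \tag{1.1}$$
When $B$ is a Wiener process, this is one of the basic models of homogenisation theory. If $b$ is centred and periodic, then $\sqrt\varepsilon X_{t/\varepsilon}$ converges to a Wiener process with enhanced diffusivity [BLP78]. The same holds for stationary ergodic flows with a square integrable stream matrix [Osa83, Oel88, FP96].

We take for $B$ a fractional Brownian motion (fBm). Its components are independent centred Gaussian processes with $\mathbf E|B^k_t-B^k_s|^2=|t-s|^{2H}$ for some $H\in(0,1)$. Komorowski, Novikov and Ryzhik [KNR14] studied the resulting homogenisation problem for periodic shear flows and obtained a diffusive limit when $H<\frac12$. For a shear flow, (1.1) can be solved explicitly, and the displacement is an additive functional of $B$. For other flows there is neither a formula nor a generator from which to write a cell problem. To our knowledge, the question has remained open even for the cellular flow. We answer it for periodic flows outside a degenerate class, and also for random flows and multiplicative noise.

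### 1.1 Description of the model

We consider
$$dX_t=V_0(X_t)\,dt+\sum_{k=1}^m V_k(X_t)\,dB^k_t,\qquad X_0=0,\qquad \operatorname{div}V_k=0, \tag{1.2}$$
understood in the sense of geometric rough paths. Let $\bar V_k$ be the spatial mean of $V_k$, and let $\bar V$ be the matrix with columns $\bar V_1,\dots,\bar V_m$. The effect of the oscillations of the medium is measured by
$$Y_t=X_t-\bar V_0t-\bar VB_t. \tag{1.3}$$
Put $Y^\varepsilon_t=\sqrt\varepsilon\,Y_{t/\varepsilon}$ and $B^\varepsilon_t=\varepsilon^HB_{t/\varepsilon}$, so that $B^\varepsilon$ is again an fBm.

Under diffusive scaling, the noise term in (1.2) acquires the factor $\varepsilon^{1/2-H}$. Hairer and Li [HL22] showed that this is the scaling at which an fBm generates a diffusion when it is modulated by an independent, rapidly mixing Markov process. In (1.2), the modulation comes from the position of the particle in a frozen medium. This is neither Markovian nor independent of $B$, and it need not mix at any rate.

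### 1.2 Description of the main results

We first state the result in its simplest setting. The general version is Theorem 2.3.

**Theorem 1.1.** *Let $H\in(0,1)$ and let $b$ be smooth, $\mathbb Z^d$-periodic, divergence-free and of mean zero. If $H\le\frac12$, assume that the values of $b$ span $\mathbb R^d$. Then, for every initial condition in (1.1),*
$$\Big(\sqrt\varepsilon\int_0^{t/\varepsilon}b(X_s)\,ds,\ B^\varepsilon_t\Big)_{t\ge0}\ \Longrightarrow\ (W,\hat B)$$
*for the topology of locally uniform convergence. Here $W$ is a Wiener process and $\hat B$ is an independent fBm. The covariance of $W$ does not depend on the initial condition, and it is positive definite whenever the values of $b$ span $\mathbb R^d$. In particular,*
$$\sqrt\varepsilon X_{\cdot/\varepsilon}\Longrightarrow W\quad\text{if }H<\tfrac12,\qquad\qquad \varepsilon^HX_{\cdot/\varepsilon}\Longrightarrow\hat B\quad\text{if }H>\tfrac12 .$$

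*Proof.* Apply Theorem 2.3 to the translates of $b$. Assumption 2.1 holds by periodicity. Assumption 2.2(a) holds if the values of $b$ span $\mathbb R^d$, and Assumption 2.2(c) holds if $H>\frac12$. ∎

**Remark 1.2.** For (1.2) we find the same dichotomy as in [HL22]. If $H<\frac12$, then $X_t-\bar V_0t$ is diffusive without any centring of $V_1,\dots,V_m$. If $H>\frac12$, it is diffusive exactly when $\bar V=0$.

**Remark 1.3.** Besides [KNR14], two works are close to ours. Random layered flows with fractional noise are studied in [SMO20], again through explicit solutions. Cifani and Flandoli [CF25] observed numerically that incompressible modes driven by persistent fractional noises produce ordinary diffusion. Theorem 2.3 proves this effect for non-degenerate finite families of modes.

In the literature on fractional multiscale systems, such as [GL20, HL22, LSo26], the fast variable oscillates in time rather than in space. The ergodic theory of fractional equations [Hai05, HP13, LS22, MM25] relies on confinement, which a stationary medium does not provide.

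**Remark 1.4.** In a random medium, our convergence holds in probability with respect to the medium, as in [Oel88, KT17] for Markovian dynamics. We do not prove an almost sure statement of the type found in [Tót18]. For $H<\frac12$ we also leave out flows with values in a hyperplane. In the plane these are the shear flows, up to an additive constant. Section 2.2 shows that the theorem can fail for them in a random medium.

### 1.3 Heuristics for the proof

Here, as in [HL22], the memory of an fBm is harmless in the presence of a second, Markovian, source of randomness. One freezes one of the two sources and shows that the conditional law becomes Gaussian, with a covariance that self-averages. As in [HL22, Sec. 5.3], a martingale is obtained by adding to the process the conditional expectation of its future increments.

To create the second source, we write $B=R+U$ with $R$ and $U$ independent, where $U$ is a train of smooth pulses with i.i.d. amplitudes. Removing an independent component from a Gaussian process is a familiar device; see for example [FF15]. The spectral density of $\dot B$ is proportional to $|\xi|^{1-2H}$. For $H<\frac12$ it vanishes at the origin, which forces every pulse to be a *closed loop*. A loop does not displace a free particle. It does displace a particle in a flow, because the vector fields fail to commute. This is the origin of both the diffusion and our non-degeneracy condition.

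We then freeze $R$, which carries all the memory, and obtain a Markov chain in a time-dependent medium. Unlike in [HL22], no spectral gap is available. We replace it by a coercivity estimate derived from controllability, together with estimates on stationary volume-preserving maps. This part of the argument adapts several known tools:

- the resolvent method of [KV86];
- the forward–backward martingales of [LZ88, Wu99];
- the sublinearity of correctors for time-dependent flows [LOY98, KO01, Feh22], which we prove in a moving frame as in [Feh22].

Section 2 contains the precise statements. Section 3 constructs the Markov chain, Section 4 proves tightness, and Section 5 identifies the limit. A Gaussian estimate is deferred to the appendix.

## 2 Precise formulation and results

**Convention.** The constants implicit in $\lesssim$ may depend on $H$, on the law of the medium, and on auxiliary objects that have been fixed. The centred ball of radius $r$ is denoted by $\mathcal B_r$.

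### 2.1 Technical assumptions on the medium

A *medium* is a tuple $\omega=(V_0,\dots,V_m)$ of smooth divergence-free vector fields on $\mathbb R^d$. We use the topology of locally uniform convergence of all derivatives, and write $\tau_x\omega=\omega(x+\cdot)$.

Fix a compact translation invariant set $\Omega$ of media and an ergodic invariant probability measure $\mu$ on $\Omega$. Every derivative of the $V_k$ is then bounded, uniformly over $\Omega$. Set $\bar V_k=\int V_k(0)\,d\mu$.

The medium is *periodic* if $\Omega$ consists of the translates of one $\mathbb Z^d$-periodic tuple. The noise is *additive* if $V_1,\dots,V_m$ are constant vectors not depending on $\omega$. Throughout, $H\in(0,1)$ if the noise is additive and $H\in(\frac14,1)$ otherwise.

Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mu)$. Derivatives of $f\in L^2(\mu)$ are those of the stationary field $x\mapsto f(\tau_x\omega)$, and vector-valued functions are treated componentwise. The spectral measure $\nu_f$ is defined by $\langle f,f\circ\tau_x\rangle=\int e^{i\xi\cdot x}\nu_f(d\xi)$. We set
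$$[f]_\pm^2=\int(|\xi|^2\wedge1)^{\pm1}\,\nu_f(d\xi).$$
The spectral theorem gives
$$[f]_+\le\|f\|,\qquad [f]_-=\sup\{\langle f,f'\rangle:[f']_+\le1\}. \tag{2.1}$$
It also shows that $[f]_-<\infty$ if and only if $f=\operatorname{div}\Psi$ for some $\Psi\in L^2(\mu)$. Any such $\Psi$ satisfies $[f]_-^2\le\|f\|^2+\|\Psi\|^2$, and the choice $\Psi=\nabla\Delta^{-1}f$ satisfies $\|\Psi\|\le[f]_-$.

**Assumption 2.1** (Finite Péclet number). The functions $\tilde V_k(\omega)=V_k(0)-\bar V_k$ satisfy $[\tilde V_k]_-<\infty$ for $0\le k\le m$.

This is the usual $\mathcal H_{-1}$ condition, equivalent to the existence of square integrable stream matrices. It is automatic in periodic media, and it cannot be dropped even for $H=\frac12$ [FP96].

By a *bracket* we mean an iterated Lie bracket of $V_0,\dots,V_m$ of length at least two.

**Assumption 2.2** (Non-degeneracy). One of the following holds.

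- **(a)** The noise is additive, $V_1,\dots,V_m$ span $\mathbb R^d$, and there is no $\omega\in\Omega$ for which $V_0$ takes its values in an affine hyperplane.
- **(b)** For every $\omega\in\Omega$, the brackets span $\mathbb R^d$ at the origin.
- **(c)** One has $H>\frac12$ and, for every $\omega\in\Omega$, the brackets together with $V_1,\dots,V_m$ span $\mathbb R^d$ at the origin.

### 2.2 Examples of media

For (1.1) with $H>\frac12$, condition (c) holds for every $b$. Condition (a) holds for cellular flows and for ABC flows with non-zero coefficients. It also holds for their uniformly small stationary perturbations.

For an example with multiplicative noise, take $d=2$, $V_0=0$ and
$$V_1=(\sin2\pi x_2,0),\quad V_2=(\cos2\pi x_2,0),\quad V_3=(0,\sin2\pi x_1),\quad V_4=(0,\cos2\pi x_1).$$
The linear span of these fields is translation invariant, and $[V_4,V_1]$ and $[V_2,V_3]$ are linearly independent at the origin. Hence (b) holds, and $X$ has a non-degenerate Brownian limit for every $H>\frac14$.

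Assumption 2.1 alone is not sufficient when $H<\frac12$. Choose rationally independent $k_j\in(0,2^{-j})$, independent uniform phases $\vartheta_j$, and $1<\gamma<\frac1{2H}$. Consider (1.1) in the plane with
$$b(x)=\Big(\sum_jk_j^\gamma\cos(k_jx_2+\vartheta_j),\,0\Big).$$
This flow has a bounded stream function. At time $t_j=k_j^{-1/H}$, the $j$th summand of $Y^1_{t_j}/\sqrt{t_j}$ has the law of
$$k_j^{\gamma-1/(2H)}\int_0^1\cos(B^2_s+\vartheta_1)\,ds,$$
and the prefactor diverges. Given $B$, the summands are independent and symmetric. The modulus of their sum therefore exceeds any level with at least half the probability that the $j$th one does. So $Y_t/\sqrt t$ is not tight.

### 2.3 Main result

Let $\mathbf E^\omega$ denote expectation over $B$ in the fixed medium $\omega$.

**Theorem 2.3.** *Under Assumptions 2.1 and 2.2, there is a deterministic matrix $\Sigma$ with the following property. Let $W$ be a Wiener process with covariance $\Sigma$ and let $\hat B$ be an independent fBm. For every bounded continuous $F$ on $C(\mathbb R_+,\mathbb R^{d+m})$,*
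$$\lim_{\varepsilon\to0}\mathbf E^\omega F(Y^\varepsilon,B^\varepsilon)=\mathbf EF(W,\hat B)\qquad\text{in }L^1(\mu).$$
*If the medium is periodic, the convergence holds for every $\omega\in\Omega$.*

*In cases (a) and (b), $\Sigma$ is positive definite. In case (c), $\ell\cdot\Sigma\ell>0$ for every $\ell\ne0$ orthogonal to $\bar V_1,\dots,\bar V_m$.*

The proof is completed in Section 5.3. From now on we fix one of the three cases of Assumption 2.2.

## 3 Construction of a fast Markov variable

### 3.1 Preliminary results

Fix $\alpha<H$ sufficiently close to $H$. Let $\mathscr C$ be the Polish space of geometric $\alpha$-Hölder rough paths on $[0,1]$, that is, the closure of the smooth paths started at $0$. Its homogeneous norm is $\|\cdot\|_\alpha$. For additive noise we retain only the first level. We use the following facts from [FV10, Chs. 9–12 and 15], which are elementary in the additive case.

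**(R1)** Equation (1.2) driven by $\mathbf w\in\mathscr C$ generates a flow of diffeomorphisms $\Phi_t^{\mathbf w}$. The flow and its spatial derivatives are continuous in $(\omega,\mathbf w)$. For $\|\mathbf w\|_\alpha\le2$, the displacement, the Jacobian and its inverse are uniformly bounded. Rough integrals of smooth functions of these quantities are then bounded by a multiple of the $C^4$ norm of the integrand on a fixed ball. The flow preserves volume, since it does so for smooth drivers.

**(R2)** The translate $\mathbf w+h$ by a Lipschitz path $h$ is well defined and jointly continuous. For smooth $h_1,\dots,h_q$, the map $z\mapsto\Phi_1^{\mathbf w+\sum z_jh_j}(0)$ is smooth, with derivatives continuous in $(\omega,\mathbf w,z)$. (View $z$ as an additional initial condition.)

**(R3)** The increments of $B$ on $[n,n+1]$ have a lift $\mathbf B_n\in\mathscr C$, the limit in probability of their dyadic piecewise linear interpolations. Its norm has all moments, and its law has full support in $\mathscr C$.

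Next we record two estimates on stationary fields. Fix a smooth probability density $\rho$ supported in $\mathcal B_1$. For $L\ge1$, put $\rho_L=L^{-d}\rho(\cdot/L)$ and
$$K_Lf=\int\rho_L(x)\,f\circ\tau_x\,dx,\qquad \Gamma_Lf=\frac{|f-K_Lf|}{L}+\sup_{|y|\le L}|\nabla K_Lf|\circ\tau_y+L|\nabla^2K_Lf|.$$

**Lemma 3.1.** *Uniformly in $L\ge1$, one has $\|\Gamma_Lf\|\lesssim[f]_+\wedge L^{-1}\|f\|$.*

*Proof.* By Sobolev's inequality on $\mathcal B_L$ and stationarity,
$$\|\Gamma_Lf\|^2\lesssim L^{-2}\int\Big(|1-\hat\rho(L\xi)|^2+\sum_{j=1}^{d+1}|L\xi|^{2j}|\hat\rho(L\xi)|^2\Big)\nu_f(d\xi)\lesssim\int(|\xi|^2\wedge L^{-2})\,\nu_f(d\xi).\qquad∎$$

Call a continuous map $\phi:\Omega\to\mathbb R^d$ a *rearrangement of size $N\ge1$* if $|\phi|\le N$ and, for every $\omega$, the map $\Phi(x)=x+\phi(\tau_x\omega)$ is a volume-preserving homeomorphism of $\mathbb R^d$. We then set $f^\phi(\omega)=f(\tau_{\phi(\omega)}\omega)$, so that
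$$f^\phi(\tau_x\omega)=f(\tau_{\Phi(x)}\omega).$$
For every fixed realisation of the noise, $X_t$ and $Y_t$ are rearrangements.

**Lemma 3.2.** *If $\phi$ is a rearrangement of size $N$, then $\omega\mapsto\tau_{\phi(\omega)}\omega$ is a bijection preserving $\mu$. Moreover,*
$$\|f^\phi-f\|\lesssim N[f]_+,\qquad [f^\phi]_\pm\lesssim N[f]_\pm .$$

*Proof.* The inverse map is given by $\phi^-(\omega)=\Phi^{-1}(0)$, which is also a rearrangement of size $N$. For bounded $f$, stationarity and a change of variables give
$$\int f^\phi\,d\mu=\frac1{|\mathcal B_L|}\int\!\!\int_{\Phi(\mathcal B_L)}f(\tau_y\omega)\,dy\,d\mu .$$
Since $\mathcal B_{L-N}\subset\Phi(\mathcal B_L)\subset\mathcal B_{L+N}$, the right side tends to $\int f\,d\mu$ as $L\to\infty$. This proves invariance. It follows that
$$\|f^\phi-f\|\le2\|f-K_Nf\|+\|(K_Nf)^\phi-K_Nf\|\le3N\|\Gamma_Nf\|\lesssim N[f]_+.$$
Hence $[f^\phi]_+\le[f]_++\|f^\phi-f\|\lesssim N[f]_+$. Applying this to $\phi^-$ and using (2.1) gives the bound on $[f^\phi]_-$. ∎

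We can now transfer Assumption 2.1 from the vector fields to the displacement. Put $N_n=C_0\lceil1+\|\mathbf B_n\|_\alpha^{1/\alpha}\rceil$.

**Lemma 3.3.** *If $C_0$ is large enough, the following holds for every realisation of the noise. The oscillations of $X$ and $Y$ on $[n,n+1]$ are at most $N_n$. For each integer $T\ge1$, the map $\omega\mapsto Y_T$ is a rearrangement of size $N=\sum_{0\le n<T}N_n$, and $[Y_T]_-\le N^2$.*

*Proof.* Cut $[n,n+1]$ into $N_n/C_0$ equal pieces. After an affine change of time, the driver on each piece has norm at most $1$, and the drift is multiplied by some $\lambda\le1$. The bounds on the oscillations follow from (R1).

Let $y(\omega)$ be the increment of $Y$ over one piece, for a particle that begins the piece at the origin. We claim that $[y]_-\lesssim1$. By (2.1), $[\cdot]_-$ is lower semicontinuous on $L^2(\mu)$. We may therefore assume that the driver $w$ is smooth, with norm at most $2$. Write $w^0_s=\lambda s$.

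The fields $\Psi_k^i=\nabla\Delta^{-1}\tilde V^i_k$ and all their derivatives belong to $L^2(\mu)$. By Sobolev's inequality, so do their $C^4$ norms on any fixed ball. Since $\det D\Phi_s=1$, Piola's identity reads
$$(\operatorname{div}\Psi)\circ\Phi_s=\operatorname{div}\big((D\Phi_s)^{-1}\,\Psi\circ\Phi_s\big).$$
Consequently,
$$y^i(\tau_x\omega)=\sum_{k=0}^m\int_0^1\tilde V_k^i(\tau_{\Phi_s(x)}\omega)\,dw^k_s=\operatorname{div}_x\sum_{k=0}^m\int_0^1D\Phi_s(x)^{-1}\,\Psi^i_k(\tau_{\Phi_s(x)}\omega)\,dw^k_s .$$
The last sum is a stationary field, and it is bounded in $L^2(\mu)$ by (R1). This proves the claim.

Finally, $Y_T$ is a sum of $N/C_0$ terms of the form $y^\phi$, where $\phi=X_t$ is the position at the start of a piece. By Lemma 3.2, each term satisfies $[y^\phi]_-\lesssim N$. It remains to take $C_0$ large. ∎

### 3.2 Controllability by pulses

Let $\mathcal A$ be the space of paths $h:[0,1]\to\mathbb R^m$ with $h_0=0$ and $\dot h\in C_c^\infty((0,1))$. In cases (a) and (b), we require in addition that $h_1=0$. We call these paths *pulses*.

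**Proposition 3.4.** *There are pulses $h^{(1)},\dots,h^{(q)}$, a non-empty open set $G\subset\mathscr C$ and $r>0$ with the following property. Let $g$ be a standard Gaussian vector in $\mathbb R^q$, and write $g\cdot h=\sum_jg_jh^{(j)}$. For every $\delta>0$ there is $c>0$ such that*
$$\mathbf P\big(\Phi_1^{\mathbf w+\delta g\cdot h}(x)\in A\big)\ge c\,\big|A\cap(\Phi_1^{\mathbf w}(x)+\mathcal B_r)\big| \tag{3.1}$$
*for all $\omega\in\Omega$, $\mathbf w\in G$, $x\in\mathbb R^d$ and Borel sets $A$.*

*Proof.* By translation invariance of $\Omega$, we may take $x=0$. For a Lipschitz driver $w$, let $x_s$ be the solution and $J_s$ its Jacobian. The derivative of the endpoint in the direction $h$ is
$$J_1\sum_{k=1}^m\int_0^1J_s^{-1}V_k(x_s)\,\dot h^k_s\,ds. \tag{3.2}$$
We first find a single $w$ for which (3.2) maps $\mathcal A$ onto $\mathbb R^d$ in every medium.

Suppose that (3.2) is not onto. Then there is a unit covector $\ell$ such that, with $p_s=\ell J_s^{-1}$, the functions $s\mapsto p_sV_k(x_s)$ are constant for $1\le k\le m$. In case (c), these constants vanish. For every smooth vector field $V$, we also have almost everywhere
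$$\frac d{ds}\,p_sV(x_s)=p_s[V_0,V](x_s)+\sum_{l=1}^mp_s[V_l,V](x_s)\,\dot w^l_s. \tag{3.3}$$

*Case (a).* Here $p_s$ itself must be constant. Since $\dot p_s=-p_sDV_0(x_s)$, we get $\ell DV_0(x_s)=0$ for all $s$.

On the other hand, $\ell DV_0$ never vanishes identically. By compactness of $\Omega\times S^{d-1}$, there are finitely many points $y_j$ and $r_0>0$ such that, for each $(\omega,\ell)$, the function $\ell DV_0$ has no zero in one of the balls $y_j+\mathcal B_{r_0}$. Choose $t_0\le1$ with $t_0\sup_{\omega,x}|V_0(x)|<r_0$. Choose $w$ so that $\sum_kV_kw^k$ visits every $y_j$ before time $t_0$. Then $x_s$ enters all of these balls, which is a contradiction.

*Cases (b) and (c).* Choose $w$ so that $\dot w$ takes each of the values $0,e_1,\dots,e_m$ on a set meeting every interval in positive measure. This is an elementary substitute for the roughness used in [HP13].

If $p_sV(x_s)$ is constant, then (3.3) and continuity force $p_s[V_l,V](x_s)=0$ for all $s$ and all $0\le l\le m$. By induction and the Jacobi identity, $\ell=p_0$ annihilates every bracket at the origin. In case (c), it also annihilates $V_1(0),\dots,V_m(0)$. This is again a contradiction.

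Surjectivity is an open condition and $\Omega$ is compact. Hence finitely many pulses $h^{(1)},\dots,h^{(q)}$ suffice for all media. Put $F(z)=\Phi_1^{\mathbf w+z\cdot h}(0)$. By (R2) and compactness, $w$ has a neighbourhood $G$ such that
$$DF(0)DF(0)^\top\gtrsim\mathrm{Id},\qquad\|F\|_{C^2(\mathcal B_1)}\lesssim1,$$
uniformly over $\omega\in\Omega$ and $\mathbf w\in G$.

Let $\Pi$ be the orthogonal projection onto $\ker DF(0)$. By the inverse function theorem, $(F,\Pi)$ maps an open subset of $\mathcal B_1$ diffeomorphically onto $(F(0)+\mathcal B_r)\times(\mathcal B_r\cap\ker DF(0))$. The radius $r$ and the upper bound on the Jacobian determinant are uniform. The density of $\delta g$ is bounded below on $\mathcal B_1$, so (3.1) follows by a change of variables. ∎

### 3.3 Splitting of the noise

Let $(g_n)_{n\in\mathbb Z}$ be i.i.d. standard Gaussian vectors in $\mathbb R^q$. Define a smooth process $U$ by $U_0=0$ and
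$$U_{n+t}-U_n=\delta\,g_n\cdot h_t,\qquad t\in[0,1].$$
For a process $Z$ and a compactly supported $\mathbb R^m$-valued step function $f$, write $Q_Z(f)=\operatorname{Var}\int f\cdot dZ$.

**Lemma 3.5.** *If $\delta>0$ is small enough, then $Q_U\le\frac12Q_B$.*

*Proof.* Recall that $Q_B(f)=c_H\int|\hat f(\xi)|^2|\xi|^{1-2H}d\xi$. Let $\psi$ be the derivative of one of the pulses. Parseval's identity for Fourier series and the Cauchy–Schwarz inequality give
$$\begin{aligned}\sum_{n}\Big|\int f\cdot\psi(\cdot-n)\Big|^2&=\frac1{2\pi}\int_0^{2\pi}\Big|\sum_{l\in\mathbb Z}\big(\hat f\cdot\overline{\hat\psi}\big)(\xi+2\pi l)\Big|^2d\xi\\&\lesssim Q_B(f)\sup_{0<\xi<2\pi}\sum_{l\in\mathbb Z}|\hat\psi(\xi+2\pi l)|^2\,|\xi+2\pi l|^{2H-1}.\end{aligned}$$
The supremum is finite, because $\hat\psi$ is a Schwartz function and $\hat\psi(0)=0$ whenever $H<\frac12$. Thus $Q_U\lesssim\delta^2Q_B$. ∎

Fix such a $\delta$. Let $R$ be a continuous centred Gaussian process, independent of $(g_n)$, with $R_0=0$ and $Q_R=Q_B-Q_U$. Then $R+U$ is an fBm, and we may assume that
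$$B=R+U.$$
Put $\mathbf R_n=\mathbf B_n-\delta g_n\cdot h\in\mathscr C$. By (R2) and (R3), this is the limit in probability of the dyadic interpolations of $R$ on $[n,n+1]$. It is therefore a function of the increments of $R$ on that interval.

These increments are Gaussian and stationary under integer shifts. Their covariances between distinct unit intervals equal those of $B$, and so tend to zero with the distance. Hence $\mathbf R=(\mathbf R_n)_{n\in\mathbb Z}$ is stationary and ergodic. The following is proved in the appendix.

**Lemma 3.6.** *One has $\mathbf P(\mathbf R_0\in G)>0$, and there is $c>0$ such that*
$$\mathbf P(\mathbf R_j\notin G\text{ for all }0\le j<n)\le\exp(-cn^{1-H}),\qquad n\ge1.$$

### 3.4 The medium seen from the particle

Call an integer $n$ *good* if $\mathbf R_{n-1}\in G$. Let $T_0<T_1<\cdots$ be the good non-negative integers. Until Section 5.3, we draw $\omega$ from $\mu$ independently of the noise, and we condition on $\{T_0=0\}$. We write $\hat{\mathbf P}$ and $\hat{\mathbf E}$ for the resulting probability and expectation. The conditioning does not affect $(g_n)$.

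Let $\mathbf Q$ be the law of $\mathbf R$ under $\hat{\mathbf P}$, and let $\theta$ be the shift on sequences. The first return map $\mathbf R\mapsto\theta^{T_1}\mathbf R$ preserves $\mathbf Q$ and is ergodic. By Lemma 3.6, $T_1$ has all moments. So does $N=\sum_{0\le n<T_1}N_n$, since
$$\|N\|_{L^p}\le\sum_{n\ge0}\hat{\mathbf P}(T_1>n)^{1/(2p)}\,\|N_n\|_{L^{2p}}<\infty.$$

Our fast variable is
$$\eta_n=\big(\tau_{X_{T_n}}\omega,\ \theta^{T_n}\mathbf R\big).$$
It is a Markov chain for the filtration $\mathcal F_n$ generated by $\omega$, $\mathbf R$ and $(g_j)_{0\le j<T_n}$. Denote its transition operator by $P$. Applying Lemma 3.2 for fixed noise shows that the chain is stationary, with marginal $\pi=\mu\otimes\mathbf Q$.

Translations act on the first component of $\eta$. From now on, $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ and $[\cdot]_\pm$ refer to $L^2(\pi)$ when applied to functions of $\eta$. Their squares are the $\mathbf Q$-averages of the corresponding quantities for $f(\cdot,\mathbf R)$, so Lemma 3.1 remains valid. Set
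$$\mathcal E(f)=\hat{\mathbf E}|f(\eta_1)-Pf(\eta_0)|^2=\|f\|^2-\|Pf\|^2 .$$

**Proposition 3.7.** *For all $f\in L^2(\pi)$ and $\ell\in\mathbb R^d$,*
$$\hat{\mathbf E}\operatorname{Var}\big(\ell\cdot X_{T_1}+f(\eta_1)\,\big|\,\eta_0\big)\gtrsim|\ell|^2+[f]_+^2. \tag{3.4}$$
*In particular, $\mathcal E(f)\gtrsim[f]_+^2$, and the chain is ergodic.*

*Proof.* The left side can only decrease if we also condition on $(g_j)_{0\le j<T_1-1}$. Put
$$x_\star=\Phi_1^{\mathbf R_{T_1-1}}(X_{T_1-1}),\qquad\eta_\star=(\tau_{x_\star}\omega,\theta^{T_1}\mathbf R).$$
Since $\mathbf R_{T_1-1}\in G$, (3.1) bounds the conditional variance from below by
$$\frac{c^2}2\iint_{\mathcal B_r^2}\big|\ell\cdot(y-z)+f(\tau_y\eta_\star)-f(\tau_z\eta_\star)\big|^2\,dy\,dz .$$
For fixed noise, $x_\star$ is a rearrangement. Hence $\eta_\star$ has law $\pi$, and the cross term has mean zero. We obtain (3.4) from the bound
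$$\iint_{\mathcal B_r^2}|e^{i\xi\cdot y}-e^{i\xi\cdot z}|^2\,dy\,dz\gtrsim|\xi|^2\wedge1.$$

If $Pf=f$, then $[f]_+=0$, so $f$ is translation invariant. By ergodicity of $\mu$, it depends only on $\mathbf R$. It is then invariant under the first return map, and hence constant. ∎

The enlarged chain $(\eta_n,(g_j)_{T_n\le j<T_{n+1}})$ is also stationary and ergodic. Indeed, each of its bounded harmonic functions is of the form $f(\eta_{n+1})$ with $Pf=f$.

## 4 Tightness of the displacement

This section establishes the following a priori bound.

**Proposition 4.1.** *One has $\hat{\mathbf E}|Y_{T_n}|^2\lesssim n$. Moreover, the linear interpolations of $i/n\mapsto n^{-1/2}Y_{T_i}$ are tight in $C([0,1],\mathbb R^d)$.*

Define the local drift by $v(\eta_0)=\hat{\mathbf E}[Y_{T_1}\,|\,\eta_0]$. Lemma 3.3 and Jensen's inequality give $[v]_-^2\le\hat{\mathbf E}N^4<\infty$. Combining this with Proposition 3.7, we obtain
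$$|\langle v,f\rangle|\lesssim\mathcal E(f)^{1/2},\qquad f\in L^2(\pi). \tag{4.1}$$

*Proof of Proposition 4.1.* For $\lambda>0$, let $f=(1+\lambda-P^*P)^{-1}v$. Then $\lambda\|f\|^2+\mathcal E(f)=\langle v,f\rangle$, so both terms on the left are bounded by (4.1). We have
$$v(\eta_1)=\lambda f(\eta_1)+\big(f(\eta_1)-Pf(\eta_0)\big)+\big(Pf(\eta_0)-P^*Pf(\eta_1)\big).$$
The first term tends to zero in $L^2$ as $\lambda\to0$. The second is bounded in $L^2$ and centred given $\eta_0$. The third is therefore bounded as well, and it is centred given $\eta_1$. Taking weak limits gives square integrable functions $m^\pm$ with
$$v(\eta_1)=m^+(\eta_0,\eta_1)+m^-(\eta_0,\eta_1),\qquad\hat{\mathbf E}[m^+\,|\,\eta_0]=\hat{\mathbf E}[m^-\,|\,\eta_1]=0.$$
It follows that
$$Y_{T_n}=\sum_{i<n}\big(Y_{T_{i+1}}-Y_{T_i}-v(\eta_i)+m^+(\eta_i,\eta_{i+1})\big)+\sum_{i<n}m^-(\eta_i,\eta_{i+1})+v(\eta_0)-v(\eta_n).$$

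The first sum is a martingale. The second, read backwards from $n$, is a martingale for the reversed chain. Both have stationary, ergodic, square integrable increments, which gives the moment bound. Both satisfy the martingale invariance principle, and time reversal preserves moduli of continuity. Finally, $\max_{i\le n}|v(\eta_i)|=o(\sqrt n)$ in probability, because $v\in L^2(\pi)$. ∎

## 5 Identification of the limit

The main step is the following approximation.

**Proposition 5.1.** *There is an $\mathcal F_n$-martingale $M$ with $M_0=0$ and stationary, ergodic, square integrable increments such that*
$$n^{-1/2}\max_{i\le n}|Y_{T_i}-M_i|\to0\qquad\text{in }\hat{\mathbf P}\text{-probability}.$$
*If $\ell\cdot\bar VU_{T_1}=0$ almost surely, then $\hat{\mathbf E}(\ell\cdot M_1)^2\gtrsim|\ell|^2$.*

We construct $M$ in Section 5.1 and estimate the remainder in Section 5.2.

### 5.1 Construction of the martingale

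For $\lambda\in(0,1)$, let $u^\lambda=\sum_{n\ge0}\lambda^nP^nv$ be the discounted expected future displacement. Taking norms in $\lambda Pu^\lambda=u^\lambda-v$ gives
$$\mathcal E(u^\lambda)+(1-\lambda^2)\|Pu^\lambda\|^2=2\langle u^\lambda,v\rangle-\|v\|^2.$$
By (4.1), both terms on the left are bounded. In particular,
$$(1-P)u^\lambda-v=-(1-\lambda)Pu^\lambda\to0\qquad\text{in }L^2(\pi)\text{ as }\lambda\to1.$$
By weak compactness and Mazur's lemma, there are convex combinations $u_j$ of the $u^\lambda$ such that
$$(1-P)u_j\to v\ \text{ in }L^2(\pi),\qquad\mathcal E(u_j-u_{j'})\to0\ \text{ as }j,j'\to\infty. \tag{5.1}$$

Define $M$ by $M_0=0$ and
$$M_{i+1}-M_i=Y_{T_{i+1}}-Y_{T_i}-v(\eta_i)+\lim_{j\to\infty}\big(u_j(\eta_{i+1})-Pu_j(\eta_i)\big),$$
where the limit is taken in $L^2$. This is a martingale with stationary, ergodic, square integrable increments. Summing over $i$ and using (5.1), we find
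$$M_n-Y_{T_n}=\lim_{j\to\infty}\big(u_j(\eta_n)-u_j(\eta_0)\big)\qquad\text{in }L^2. \tag{5.2}$$

Suppose that $\ell\cdot\bar VU_{T_1}=0$. Then $\ell\cdot(X_{T_1}-Y_{T_1})$ is a function of $\eta_0$, and (3.4) gives
$$\hat{\mathbf E}(\ell\cdot M_1)^2=\lim_j\hat{\mathbf E}\operatorname{Var}\big(\ell\cdot X_{T_1}+\ell\cdot u_j(\eta_1)\,\big|\,\eta_0\big)\gtrsim|\ell|^2.$$
This is the last assertion of Proposition 5.1.

### 5.2 Convergence of the remainder

The form $\mathcal E$ controls the variation of $u_j$ in space, but not its variation in time. For the latter we use that a rearrangement has very little effect on large-scale averages.

**Lemma 5.2.** *Let $\phi$ be a rearrangement of size $N$ with $[\phi]_-\le N^2$, and let $f\in L^2(\mu)$. Then, uniformly in $L\ge1$,*
$$L\|K_L(f^\phi-f)\|_{L^1(\mu)}\lesssim N^3[f]_+ .$$
*Moreover, the left side tends to zero as $L\to\infty$.*

*Proof.* For $L\le N$, the bound follows from Lemma 3.2. Let $L>N$ and put $F=f^\phi$. Since $\Phi$ preserves volume,
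$$K_L(f^\phi-f)(\omega)=\int k(x)\,F(\tau_x\omega)\,dx,\qquad k(x)=\rho_L(x)-\rho_L(\Phi(x)). \tag{5.3}$$
The kernel $k$ has integral zero and is supported in $\mathcal B_{2L}$. It satisfies
$$|k(x)|\lesssim NL^{-d-1},\qquad|k(x)+\nabla\rho_L(x)\cdot\phi(\tau_x\omega)|\lesssim N^2L^{-d-2}. \tag{5.4}$$

Thus (5.3) equals $\operatorname{div}K_L(\phi F)$, up to an error of order $N^2L^{-2}\|F\|$ in $L^1(\mu)$. The multiplier $L\xi\hat\rho(L\xi)$ is bounded and tends to zero pointwise. Since $\phi F\in L^2(\mu)$, we get $L\|\operatorname{div}K_L(\phi F)\|\to0$. This proves the second claim.

For the first claim, Lemma 3.1 gives $\|F-K_1F\|+\|\nabla K_1F\|\lesssim[F]_+$. Replacing $F$ by $K_1F$ in (5.3) therefore costs $O(NL^{-1}[F]_+)$. As $k$ has integral zero, we may then replace $K_1F(\tau_x\omega)$ by
$$\chi(x)=K_1F(\tau_x\omega)-K_1F(\omega).$$
On $\mathcal B_{2L}$, this function satisfies $\|\chi(x)\|\lesssim L[F]_+$ and $\|\nabla\chi(x)\|\lesssim[F]_+$. By (5.4), replacing $k$ by $-\nabla\rho_L\cdot\phi$ now costs $O(N^2L^{-1}[F]_+)$.

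Write $\phi^i=\operatorname{div}\Psi^i$ with $\|\Psi^i\|\le N^2$. Integration by parts turns the remaining term into
$$\sum_{i=1}^d\int\Psi^i(\tau_x\omega)\cdot\big(\chi\,\nabla\partial_i\rho_L+\partial_i\rho_L\,\nabla\chi\big)(x)\,dx.$$
By Cauchy–Schwarz, its $L^1(\mu)$ norm is $O(N^2L^{-1}[F]_+)$. We conclude using $[F]_+\lesssim N[f]_+$. ∎

We now pass to the frame that moves with the frozen part of the noise. Set
$$\Theta(\omega,\mathbf R)=\big(\tau_{\bar V_0T_1+\bar VR_{T_1}}\omega,\ \theta^{T_1}\mathbf R\big),\qquad Z_n=Y_{T_n}+\bar VU_{T_n}.$$
The map $\Theta$ preserves $\pi$ and commutes with translations. Furthermore,
$$\eta_n=\tau_{Z_n}\Theta^n\eta_0,\qquad\hat{\mathbf E}|Z_n|^2\lesssim n. \tag{5.5}$$
The bound follows from Proposition 4.1 and $\hat{\mathbf E}|U_{T_n}|^2\lesssim\hat{\mathbf E}T_n=n\,\hat{\mathbf E}T_1$.

**Lemma 5.3.** *Define a seminorm on $L^2(\pi)$ by*
$$\mathcal N_L(u)=\|\Gamma_Lu\|+L\|K_L(Pu-u\circ\Theta)\|_{L^1(\pi)}.$$
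*Then $\sup_j\mathcal N_L(u_j)\to0$ as $L\to\infty$.*

*Proof.* By (5.1) and Proposition 3.7, the sequence $(u_j)$ is Cauchy for $[\cdot]_+$. It therefore suffices to show that $\mathcal N_L(u)\lesssim[u]_+$ uniformly in $L$, and that $\mathcal N_L(u)\to0$ for each fixed $u$. Lemma 3.1 gives both properties for $\|\Gamma_Lu\|$.

For the other term, fix $\mathbf R$ and let $\mathbf E_g$ denote expectation over the pulses. Put
$$f=u\circ\Theta(\cdot,\mathbf R),\qquad\phi=Y_{T_1},\qquad\zeta=\bar VU_{T_1},\qquad f_\zeta=f\circ\tau_\zeta.$$
By (5.5), $u(\eta_1)=(f_\zeta)^\phi(\omega)$. Since $\zeta$ does not depend on $\omega$,
$$K_L(Pu-u\circ\Theta)=\mathbf E_gK_L\big((f_\zeta)^\phi-f_\zeta\big)+\mathbf E_g\big((K_Lf)\circ\tau_\zeta-K_Lf\big).$$

Lemmas 3.3 and 5.2 apply inside the first expectation, and $[f_\zeta]_+=[f]_+$. By Cauchy–Schwarz,
$$\hat{\mathbf E}\big(N^3[f]_+\big)\lesssim[u\circ\Theta]_+=[u]_+.$$
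This gives the uniform bound for the first term. Its convergence to zero follows by dominated convergence.

For the second term, $\mathbf E_g\zeta=0$ and $\mathbf E_g|\zeta|^2\lesssim T_1$. Taylor's formula bounds its $L^2(\mu)$ norm by a multiple of $T_1\|\nabla^2K_Lf\|$. After integration over $\mathbf R$, its contribution to $\mathcal N_L(u)$ is $O(\|\Gamma_Lu\|)$. ∎

*Proof of Proposition 5.1.* Fix $A\ge1$ and set $L=A\sqrt n$. For $u\in L^2(\pi)$, we pass from $u(\eta_n)$ to $u(\eta_0)$ through the intermediate values
$$K_Lu(\eta_n),\quad K_Lu(\Theta^n\eta_0),\quad K_Lu(\Theta^{n-1}\eta_0),\quad\dots,\quad K_Lu(\eta_0).$$
On the event $\{|Z_n|\le L\}$, (5.5) then yields
$$|u(\eta_n)-u(\eta_0)|\le L\big(\Gamma_Lu(\eta_n)+\Gamma_Lu(\Theta^n\eta_0)+\Gamma_Lu(\eta_0)\big)+\sum_{i<n}|K_L(u\circ\Theta-u)|(\Theta^i\eta_0).$$
Every argument on the right has law $\pi$. Write $u\circ\Theta-u=(u\circ\Theta-Pu)-(1-P)u$, take $u=u_j$, and let $j\to\infty$. By (5.1) and (5.2),
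$$\hat{\mathbf E}\big[|M_n-Y_{T_n}|\,;\,|Z_n|\le L\big]\le\Big(3L+\frac nL\Big)\sup_j\mathcal N_L(u_j)+n\|K_Lv\|. \tag{5.6}$$

We have $L^2|\hat\rho(L\xi)|^2\lesssim|\xi|^{-2}$ and $[v]_-<\infty$. Dominated convergence therefore gives $L\|K_Lv\|\to0$. Together with Lemma 5.3, this shows that (5.6) is $o(\sqrt n)$.

By (5.5), $\hat{\mathbf P}(|Z_n|>L)\lesssim A^{-2}$. As $A$ is arbitrary, $n^{-1/2}(M_n-Y_{T_n})\to0$ in probability. The interpolations of $i/n\mapsto n^{-1/2}(M_i-Y_{T_i})$ are tight, by Proposition 4.1 and the invariance principle for $M$. Their finite-dimensional distributions tend to zero, so they tend to zero uniformly in probability. ∎

### 5.3 Proof of Theorem 2.3

Set
$$\Sigma=\frac{\hat{\mathbf E}(M_1\otimes M_1)}{\hat{\mathbf E}T_1}.$$
In cases (a) and (b), $U$ vanishes at the integers. In case (c), $\ell\cdot\bar VU=0$ whenever $\ell$ is orthogonal to $\bar V_1,\dots,\bar V_m$. The positivity statements thus follow from Proposition 5.1.

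**Conditional convergence.** By Birkhoff's theorem, the averaged conditional covariances of the increments of $M$ converge almost surely to $\hat{\mathbf E}(M_1\otimes M_1)$. The conditional Lindeberg condition holds almost surely for the same reason. These are the hypotheses of the martingale invariance principle [JS03, Thm VIII.3.33]. It therefore applies conditionally on $\eta_0=\eta$, for $\pi$-almost every $\eta$.

Next, $T_n/n\to\hat{\mathbf E}T_1$ almost surely. The oscillation of $Y$ on $[T_i,T_{i+1}]$ is bounded by a variable with the law of $N$, so the largest of the first $n$ oscillations is $o(\sqrt n)$ in probability. Together with Proposition 5.1, this shows that, for every bounded Lipschitz $F$ on $C(\mathbb R_+,\mathbb R^d)$,
$$e_\varepsilon(\eta):=\big|\hat{\mathbf E}[F(Y^\varepsilon)\,|\,\eta_0=\eta]-\mathbf EF(W)\big|\to0\qquad\text{in }L^1(\pi). \tag{5.7}$$
The conditional expectation here is an average over the pulses, and so it is defined for every $\eta$.

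**Removing the conditioning.** We return to the original law of the noise. We let $\omega$ either have law $\mu$ or, in the periodic case, be fixed.

For fixed $n$, the difference between $Y^\varepsilon$ and $\sqrt\varepsilon(Y_{T_n+\cdot/\varepsilon}-Y_{T_n})$ tends to zero locally uniformly in probability. This follows from Lemma 3.3, since $\max_{j\le k}N_j=o(\sqrt k)$. Let $s_n$ be the mass of the part of the law of $\eta_n$ that is singular with respect to $\pi$. The Markov property and (5.7) give
$$\limsup_{\varepsilon\to0}\mathbf E\big|\mathbf E[F(Y^\varepsilon)\,|\,\omega,\mathbf R]-\mathbf EF(W)\big|\le\limsup_{\varepsilon\to0}\mathbf Ee_\varepsilon(\eta_n)\le2\|F\|_\infty s_n. \tag{5.8}$$

Decomposing according to the value of $T_n$ shows that the law of $\theta^{T_n}\mathbf R$ is absolutely continuous with respect to $\mathbf Q$. If $\omega$ has law $\mu$, Lemma 3.2 then gives $s_n=0$.

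Now let $\omega$ be fixed and periodic. Given $\mathbf R$, the positions $X_{T_i}$ form a Markov chain. Its transitions preserve absolute continuity with respect to Lebesgue measure, because the flow preserves volume. By (3.1), each transition probability has an absolutely continuous part of mass at least $c|\mathcal B_r|$. The singular part of the conditional law of $X_{T_n}$ therefore has mass at most $(1-c|\mathcal B_r|)^n$.

Since $\mu$ is the image of Lebesgue measure on the torus under $x\mapsto\tau_x\omega$, we obtain $s_n\le(1-c|\mathcal B_r|)^n$. In both cases, the left side of (5.8) is thus zero.

**Joint convergence.** The process $\varepsilon^HU_{\cdot/\varepsilon}$ tends to zero locally uniformly in probability. Indeed, $\sup_{t\le n}|U_t|$ is $O(\sqrt{\log n})$ in probability in cases (a) and (b). In case (c) it is $O(\sqrt n)$, and $H>\frac12$.

We may therefore replace $B^\varepsilon$ by $\varepsilon^HR_{\cdot/\varepsilon}$, which is a function of $\mathbf R$. For bounded Lipschitz $F$ and $F'$, conditioning on $(\omega,\mathbf R)$ and using (5.8) gives
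$$\mathbf E^\omega\big[F(Y^\varepsilon)F'(B^\varepsilon)\big]\to\mathbf EF(W)\,\mathbf EF'(\hat B).$$
The convergence holds in $L^1(\mu)$, and for every $\omega$ in the periodic case.

A countable family of such products determines weak convergence. This settles the periodic case. In general, it shows that every sequence $\varepsilon\to0$ has a subsequence along which the joint laws converge for $\mu$-almost every $\omega$. The theorem follows by dominated convergence. ∎

## Appendix A. A bound on the waiting times

We use the following inequality [CDP15, Thm 1(i)]. Let $(\xi_1,\dots,\xi_n)$ be a centred Gaussian vector made of finite-dimensional blocks. Suppose that its covariance matrix is at most $p\ge1$ times its block diagonal part. Then, for all measurable $F_j\ge0$,
$$\mathbf E\prod_jF_j(\xi_j)\le\prod_j\big(\mathbf EF_j(\xi_j)^p\big)^{1/p}. \tag{A.1}$$

*Proof of Lemma 3.6.* For $a\in\mathbb R^q$ and every step function $f$, Lemma 3.5 gives
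$$\operatorname{Cov}\Big(a\cdot g_0,\int f\cdot dB\Big)^2\le|a|^2Q_U(f)\le\tfrac12|a|^2Q_B(f).$$
The conditional covariance of $g_0$ given $B$ is therefore at least $\frac12\mathrm{Id}$. By (R3), the pair $(\mathbf B_0,g_0)$ has full support. Translation is continuous, so $\kappa=\mathbf P(\mathbf R_0\in G)$ is positive.

Let $f_j$ be step functions supported in $[j,j+1]$. We claim that
$$\Big|\operatorname{Cov}\Big(\int f_i\cdot dB,\int f_j\cdot dB\Big)\Big|\lesssim(1+|i-j|)^{2H-2}\,Q_B(f_i)^{1/2}Q_B(f_j)^{1/2}. \tag{A.2}$$
For $|i-j|\le2$, this is the Cauchy–Schwarz inequality. Otherwise the covariance equals
$$H(2H-1)\iint f_i(s)\cdot f_j(t)\,|t-s|^{2H-2}\,ds\,dt.$$
Near the domain of integration, the kernel and its first two derivatives are $O(|i-j|^{2H-2})$. The covariance is thus bounded by a multiple of $|i-j|^{2H-2}\|f_i\|_{W^{-1,2}}\|f_j\|_{W^{-1,2}}$.

It remains to see that $\|f_j\|_{W^{-1,2}}^2\lesssim Q_B(f_j)$. For $H\ge\frac12$, this follows from $(1+\xi^2)^{-1}\le|\xi|^{1-2H}$. For $H<\frac12$, Hölder's and Sobolev's inequalities give $\|f_j\|_{L^2}\le\|f_j\|_{L^{1/H}}\lesssim Q_B(f_j)^{1/2}$. This proves (A.2).

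We have $\sum_{|j|\le n}(1+|j|)^{2H-2}\lesssim n^H$ and $Q_R\le Q_B\le2Q_R$. Hence
$$Q_R\Big(\sum_{0\le j<n}f_j\Big)\le Cn^H\sum_{0\le j<n}Q_R(f_j).$$
We may therefore apply (A.1) with $p=Cn^H$, taking for $\xi_j$ the increments of $R$ over the dyadic subintervals of $[j,j+1]$ of a given length. With $F_j(\xi_j)=\mathbf P(\mathbf R_j\notin G\,|\,\xi_j)$, the right side of (A.1) is at most $(1-\kappa)^{n/p}$. As the mesh tends to zero, martingale convergence gives $F_j(\xi_j)\to\mathbf 1_{\{\mathbf R_j\notin G\}}$, and the lemma follows. ∎
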